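# Crossing estimates without symmetry and the critical probability of stationary tessellations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Bernoulli percolation on the cells of a stationary trivalent tessellation of the plane has critical probability exactly 1/2, under one moment condition whose exponent is optimal. No mixing, ergodicity, isotropy or positive association is assumed. This answers a question of Ziesche. The main tool is an orthogonality identity for critical site percolation on an arbitrary triangulation, which bounds crossing probabilities in terms of effective conductance. It also proves Rolla's conjecture on triangulations of the square lattice and Benjamini's conjecture on transient triangulations.

## 1. Introduction

A *tessellation* $m$ of $\mathbb R^d$, $d\ge2$, is a locally finite cover by compact convex *cells* with nonempty, disjoint interiors. Two cells are adjacent in the graph $G_m$ if their intersection has dimension $d-1$, and in $G_m^*$ if they intersect. Write $\deg Z$ for the degree of a cell $Z$ in $G_m$, and $z(Z)$ for its barycentre. Under $\mathbb P_p$, cells are independently black with probability $p$ and white otherwise.

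The *valence* of $m$ is the supremum of the number of cells containing a common $(d-2)$-dimensional convex set. We call $m$ *trivalent* if its valence is 3. In the plane this is equivalent to $G_m=G_m^*$.

### Previous results

Ziesche [Z] proved $p_c\ge1/2$ for stationary planar tessellations in which the expected number of cells meeting the unit square is finite. Glazman, Harel and Zelesko [GHZ] proved this bound for invariantly amenable unimodular planar graphs.

Ziesche also proved $0<p_c<1$ under either of two hypotheses [Z, Theorems 4.2 and 5.2]. One is polynomial scale-mixing together with a $(d+\varepsilon)$-th moment of the cell diameter. The other is a lattice-animal condition called tameness. He could not treat STIT or Poisson hyperplane tessellations. He asked whether $p_c=1/2$ holds for trivalent planar tessellations beyond the Poisson–Voronoi case.

The value $1/2$ is known for periodic triangulations, starting with the triangular lattice [K]. It is also known for models built from independent randomness, such as Poisson–Voronoi [BR1], Johnson–Mehl [BR2], and $\mathbb Z^2$ with independent fair diagonals [R]. Rolla [R] conjectured it for every choice of diagonals. The general box-crossing theorem of [KT] requires symmetry and positive association.

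Benjamini [B] conjectured that every transient plane triangulation of bounded degree percolates at $p=1/2$, and asked about the converse. Peled [P] proved these statements with $1/2$ replaced by constants close to 1 and to 0, respectively.

### New results

**Theorem 1.** Let $M$ be a stationary random tessellation of $\mathbb R^d$ with
$$\lambda:=\mathbb E\sum_{Z\in M:\ z(Z)\in[0,1)^d}\deg(Z)\operatorname{diam}(Z)^d<\infty. \tag{1}$$
Almost every realization $m$ has the following properties.

- **(a)** If $d=2$ and $m$ is trivalent, there is a.s. no infinite black cluster for $p\le1/2$, and exactly one for $p>1/2$. At $p=1/2$, for every axis-parallel rectangle $R$, the probability of a black horizontal crossing of $tR$ stays bounded away from 0 and 1 as $t\to\infty$.
- **(b)** If $d=2$, then $p_c(G_m^*)\le 1/2\le p_c(G_m)$.
- **(c)** For every $d\ge2$, if $m$ is trivalent then $p_c(G_m)\le1/2$. If its valence is at most $\Delta$, then $p_c(G_m)\le1-\frac14(4\Delta)^{-5\Delta^2}$.

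The exponent is optimal in the plane: there is a stationary trivalent planar tessellation with $p_c=1$ for which (1) holds with the exponent 2 replaced by any $s\in[0,2)$.

In particular, $p_c=1/2$ for planar STIT tessellations and for the Voronoi tessellation of the Ginibre process. Also, $p_c<1$ for STIT and Poisson hyperplane tessellations in every dimension (Section 5.5). Because of the factor $\deg Z$, we do not claim that (1) follows from the hypotheses of [Z]. We do not address $p_c>0$ for $d\ge3$.

The crossing estimate behind Theorem 1 concerns a single finite graph. A *quad* is a finite simple plane graph whose outer face is bounded by a chordless 4-cycle $s\,s'\,t\,t'$ and whose other faces are triangles. Its remaining vertices are *inner*. Its *conductance* is
$$\mathcal C=\min\Big\{\sum_{xy}(u(x)-u(y))^2:\ u(s)=0,\ u(t)=1\Big\},$$
where the sum is over edges not incident to $s'$ or $t'$.

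**Theorem 2.** Colour the inner vertices of a quad with $p=1/2$. Let $N$ be the number of black clusters adjacent to both $s$ and $t$. Then
$$\mathbb E N\le3\,\mathcal C,\qquad \mathbb P(\text{some black cluster is adjacent to both }s'\text{ and }t')\ge2^{-12\,\mathcal C}.$$

A *plane triangulation* is the graph of a locally finite simplicial triangulation of $\mathbb R^2$.

**Theorem 3.** Consider site percolation with $p=1/2$ on a plane triangulation $T$.

- **(a)** If the dual graph is transient, there is a.s. an infinite black cluster.
- **(b)** If $T$ is recurrent, there is a.s. none.

Thus a plane triangulation of bounded degree percolates at $1/2$ if and only if it is transient.

Rolla's conjecture is Corollary 10.

**Credit for ideas.** Colour switching comes from Aizenman, Duplantier and Aharony [ADA] and Smirnov [S], and the use of cube roots of unity is Smirnov's. Beffara [Be] studied this argument on general triangulations. Our contours are related to the simple cluster boundaries of Hongler and Smirnov [HS]. The new step is to apply colour switching to all pairs of faces and read it as an orthogonality relation. The passage from crossing estimates to the threshold follows the classical scheme of Kesten and Russo.

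We use the standard *Hex lemma*. If the boundary of a coloured triangulated disc consists of four arcs of alternating colours, then either a black path joins the black arcs or a white path joins the white arcs, but not both.

## 2. An orthogonality identity

In this section $T$ is a finite triangulation of the oriented sphere. Multiple edges are allowed, but loops are not. Vertices are coloured with $p=1/2$, and paths may have length zero.

Let $f\ne f'$ be faces, $\pi:V(f)\to V(f')$ a bijection, and $x\in V(f)$. Let $A(\pi,x)$ be the event that there are three vertex-disjoint paths, from $v$ to $\pi(v)$ for $v\in V(f)$, such that the path from $x$ is white and the other two are black.

**Lemma 4 (colour switching).** The event $A(\pi,x)$ is empty unless $\pi$ reverses the cyclic orientation. Its probability does not depend on $x$.

*Proof.* Write $V(f)=\{a,b,c\}$, with images $a',b',c'$. Consider three disjoint paths as above, the one from $a$ black and the one from $b$ white. Let $A^\bullet$ and $A^\circ$ be the events that they exist with the third path black and white, respectively. Then $A^\bullet=A(\pi,b)$, and $A^\circ$ is the colour reversal of $A(\pi,a)$. For the second claim it therefore suffices to show $\mathbb P(A^\bullet)=\mathbb P(A^\circ)$.

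When $a$ is black and $b$ is white, follow the interface. That is, leave $f$ across its side $ab$, and leave each face entered across its other bichromatic side. Stop on entering $f'$ or returning to $f$. Let $S$ be the set of endpoints of the crossed edges. Whether a given walk occurs depends only on the colours in its set $S$. Let $E$ be the event that the walk enters $f'$ across its side $a'b'$, with $a'$ black. On $E$, the set $S$ contains a black path from $a$ to $a'$ and a white path from $b$ to $b'$.

Suppose that $A^\bullet$ or $A^\circ$ occurs. If the sides $ab$ and $a'b'$ are the same edge, then $a=a'$ and $b=b'$. In this case $\pi$ reverses orientation, and $E$ holds with $S=\{a,b\}$.

Otherwise these two sides and the first two paths form a simple cycle. The third path avoids the cycle, so it lies on one side of it, together with $f$ and $f'$. The cycle traverses $a\to b$ and $b'\to a'$ in the same direction, so $\pi$ reverses orientation. The walk starts by crossing to the other side of the cycle. It can come back only across $a'b'$, the only other bichromatic edge of the cycle. Hence $E$ holds and $S$ misses the third path.

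Thus $A^\bullet$ is the event that $E$ holds and a black path avoiding $S$ joins $c$ to $c'$. The same description holds for $A^\circ$ with a white path. Conditioning on the walk and reversing all colours outside $S$ proves the equality. ∎

Call a face $f$ *marked* if it has exactly one white vertex, denoted $w(f)$. The opposite side is its *black side*. Recall that the *blocks* of a graph partition its edges, two distinct edges being in the same block exactly when they lie on a common simple cycle.

For marked faces, write $f\sim f'$ if their white vertices lie in the same white cluster and their black sides lie in the same block of the black subgraph. This is an equivalence relation. Let $\mathcal K$ be its set of classes.

Label the vertices of each face $f$ counterclockwise by $\zeta_f(\cdot)=1,e^{2\pi i/3},e^{4\pi i/3}$. Put $X_f=\zeta_f(w(f))$ if $f$ is marked, and $X_f=0$ otherwise.

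**Proposition 5.** For all deterministic complex numbers $(g_f)$,
$$\mathbb E\sum_{K\in\mathcal K}\Big|\sum_{f\in K}g_fX_f\Big|^2=\frac38\sum_f|g_f|^2. \tag{2}$$

*Proof.* The left side equals $\sum_{f,f'}g_f\overline{g_{f'}}\,\mathbb E[X_f\overline{X_{f'}}\mathbf 1_{f\sim f'}]$. A face is marked with probability $3/8$, so the diagonal terms give the right side.

Let $f\ne f'$. Two black edges lie in the same block exactly when two disjoint black paths join the ends of one to the ends of the other. So $f\sim f'$ exactly when some $A(\pi,x)$ occurs. The pair $(\pi,x)$ is then unique, because $x=w(f)$, $\pi(x)=w(f')$, and $\pi$ reverses orientation. Hence
$$\mathbb E[X_f\overline{X_{f'}}\mathbf 1_{f\sim f'}]=\sum_{\pi\text{ reversing}}\ \sum_{x\in V(f)}\mathbb P(A(\pi,x))\,\zeta_f(x)\,\overline{\zeta_{f'}(\pi(x))}.$$
For a reversing $\pi$ we have $\overline{\zeta_{f'}(\pi(x))}=c_\pi\zeta_f(x)$, with $c_\pi$ independent of $x$. By Lemma 4, each inner sum is a multiple of $\sum_x\zeta_f(x)^2=0$. ∎

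**Lemma 6 (contours).** Let $H$ be a block of the black subgraph that contains a cycle. Let $\Omega$ be a face of $H$ that is not a face of $T$. Then the faces of $T$ inside $\Omega$ with a side on $\partial\Omega$ form one class $K(H,\Omega)\in\mathcal K$. Their black sides are the edges of the simple cycle $\partial\Omega$, each taken once. Distinct pairs $(H,\Omega)$ give distinct classes.

*Proof.* Every face of such a block is bounded by a simple cycle. Let $f\subset\Omega$ have a side on $\partial\Omega$. If its third vertex were black, all its sides would lie in $H$, giving $f=\Omega$. So $f$ is marked.

Take two such faces with different white vertices, and remove both faces from $\overline\Omega$. What remains is a triangulated disc. Its boundary consists of two black arcs separated by the two white vertices. A black path through $\Omega$ joining these arcs would belong to $H$, which is impossible because $\Omega$ is a face of $H$. By the Hex lemma, a white path joins the two white vertices. So all these faces are equivalent.

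Conversely, a face equivalent to them has its white vertex in $\Omega$ and its black side in $H$. It is therefore one of them. Finally, any face in the class determines $H$ and $\Omega$. ∎

We choose $g_f$ as follows. Let $e_{f,x}$ be the side of $f$ opposite to $x$, oriented with $f$ on its left. Let $\alpha$ be a real antisymmetric function on oriented edges whose sum around $f$ is zero. Set $g_f=\frac23\sum_x\alpha(e_{f,x})\overline{\zeta_f(x)}$. A direct calculation gives
$$\operatorname{Re}\big(g_f\zeta_f(x)\big)=\alpha(e_{f,x})\quad(x\in V(f)),\qquad |g_f|^2=\frac23\sum_x\alpha(e_{f,x})^2. \tag{3}$$
With this choice, $\operatorname{Re}\sum_{f\in K(H,\Omega)}g_fX_f$ is the sum of $\alpha$ around $\partial\Omega$.

## 3. Proof of Theorem 2

A *crossing* is a simple path from $s$ to $t$ whose other vertices are inner. Its colour refers to its inner vertices.

**The bound on $\mathbb EN$.** Let $u$ attain $\mathcal C$, and put $\alpha(x\to y)=u(y)-u(x)$ on edges not incident to $s'$ or $t'$. Glue the edge $ss'$ to $ts'$, and $st'$ to $tt'$. This gives a loopless triangulation $T$ of the sphere, in which $s$ and $t$ become one vertex $o$. Edges keep their values of $\alpha$.

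On faces containing neither $s'$ nor $t'$, choose $g_f$ as in (3). On a face containing $x\in\{s',t'\}$, put $g_f=\alpha(e_{f,x})\overline{\zeta_f(x)}$. Each edge borders two faces, so $\sum_f|g_f|^2\le2\mathcal C$.

Colour $o,s',t'$ independently as well. With probability $1/8$, independently of the inner colours, $o$ is black and $s',t'$ are white. On this event, $\operatorname{Re}(g_fX_f)=\alpha(e_{f,w(f)})$ for every marked face.

Still on this event, let $C$ be a cluster counted by $N$. A crossing through $C$ becomes a black cycle of $T$ separating $s'$ from $t'$. Its block $H_C$ has vertices in $C\cup\{o\}$, so different clusters give different blocks. The two faces of $H_C$ containing $s'$ and $t'$ are distinct, and the boundary of each separates $s'$ from $t'$.

A simple cycle of $T$ avoiding $s'$ and $t'$ comes either from a crossing or from a cycle of the quad. In the second case it does not separate $s'$ from $t'$. So both boundaries come from crossings, and $\alpha$ sums to $\pm1$ around each.

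By Lemma 6, at least $2N$ classes satisfy $|\sum_{f\in K}g_fX_f|\ge1$. Now (2) gives $\frac18\cdot2\,\mathbb EN\le\frac38\cdot2\,\mathcal C$, that is, $\mathbb EN\le3\mathcal C$.

**The crossing probability.** Regard $s'$ as the bottom, and order crossings by inclusion of the regions below them. The union of two crossings contains a crossing below both. Crossings of opposite colours share no inner vertex and are comparable. We can therefore let $\Gamma_1$ be the lowest monochromatic crossing, and $\Gamma_{i+1}$ the lowest monochromatic crossing whose inner vertices lie strictly above $\Gamma_i$. Continue as long as possible, obtaining $\Gamma_1,\dots,\Gamma_J$ with $J\ge0$.

The paths $\Gamma_1,\dots,\Gamma_i$ are determined by the colours on and below $\Gamma_i$. Reversing all colours strictly above $\Gamma_i$ therefore preserves the whole sequence of paths, and reverses the colours of $\Gamma_{i+1},\dots,\Gamma_J$. Reversing every colour also preserves the sequence. Hence, given the sequence, its $J$ colours are independent and fair.

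Black crossings separated by a white crossing belong to different clusters. So $N$ is at least the number of black runs in this colour sequence, which gives $\mathbb EN\ge\mathbb EJ/4$.

If all the $\Gamma_i$ are white, then $N=0$. Indeed, by induction a black crossing would lie strictly above every $\Gamma_i$, contradicting the maximality of $J$. By Jensen's inequality,
$$\mathbb P(N=0)\ge\mathbb E\,2^{-J}\ge2^{-\mathbb EJ}\ge2^{-12\mathcal C}.$$
By the Hex lemma, $N=0$ means that a white cluster is adjacent to both $s'$ and $t'$. Exchanging colours finishes the proof. ∎

## 4. Deterministic trivalent tessellations

Let $m$ be a planar tessellation. Its cells are polygons. A *node* is a point lying in at least three cells, and an *edge* of $m$ is a one-dimensional intersection of two cells. A cell $Z$ contains exactly $\deg Z$ nodes.

In this section $m$ is trivalent and all rectangles are axis-parallel. Put
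$$B(x,r)=x+[-r,r]^2,\qquad W(S)=\sum_{Z\cap S\ne\emptyset}\deg(Z)\operatorname{diam}(Z)^2.$$
A curve is *white* if it lies in the union of the white cells, and *black* if it avoids that union. Since intersecting cells are adjacent, connectivity by curves agrees with connectivity in $G_m$. Every rectangle has either a black crossing in a given direction or a white crossing in the other direction, but not both.

**Lemma 7.** A rectangle $R$ of width $\ell$ has a black vertical crossing with $\mathbb P_{1/2}$-probability at least $2^{-36W(R)/\ell^2}$. The same holds with the axes exchanged.

*Proof.* Approximate $R$ by slightly narrower and taller rectangles that meet no new cells. We may thus assume that $\partial R$ contains no node and that each corner is interior to a cell.

The sets $Z\cap R$ and the four sides of $R$ then have a quad as their adjacency graph, with $s$ and $t$ the left and right sides. Let $u(Z)$ be the distance from the left side to some point of $Z\cap R$, divided by $\ell$. An edge $ZZ'$ of the quad contributes at most $2(\operatorname{diam}(Z)^2+\operatorname{diam}(Z')^2)/\ell^2$ to the energy of $u$. An edge $Zs$ or $Zt$ contributes at most $\operatorname{diam}(Z)^2/\ell^2$. Since $\deg Z\ge3$, we get $\mathcal C\le3W(R)/\ell^2$. Apply Theorem 2. ∎

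Call $m$ *$(A,r)$-regular* in a square $\Lambda$ if all cells meeting $\Lambda$ have diameter at most $r$, and
$$W(B(y,t))\le At^2\quad\text{whenever }t\ge r\text{ and }B(y,t)\subset\Lambda.$$
Let $\mathrm{Arm}(x,r,R)$ be the event that a white curve joins $B(x,r)$ to $\partial B(x,R)$.

**Lemma 8.** Let $m$ be $(A,r)$-regular in $B(x,R)$, with $R\ge r$.

1. For $p\ge1/2$, we have $\mathbb P_p(\mathrm{Arm}(x,r,R))\le C(r/R)^c$, where $c,C>0$ depend only on $A$.
2. For $p>1/2$, we have $\mathbb P_p(\mathrm{Arm}(x,r,R))\le Ce^{-cR/r}$, where $c,C>0$ depend only on $A$ and $p$.

*Proof.* The closed annulus between $B(y,t)$ and $B(y,2t)$ is the union of four $t\times4t$ rectangles. Let $O(y,t)$ be the event that all four have black crossings in the long direction. It excludes $\mathrm{Arm}(y,t,2t)$. By Lemma 7 and Harris's inequality,
$$\mathbb P_p(O(y,t))\ge2^{-576A}\qquad\text{if }p\ge\tfrac12,\ t\ge r,\ B(y,2t)\subset B(x,R). \tag{4}$$
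The events $O(x,4^jr)$ with $2\cdot4^jr\le R$ depend on disjoint sets of cells. This proves part 1.

For part 2 we may assume $p<1$. We use Talagrand's inequality [T]: there is a universal $c_0>0$ such that every nontrivial increasing event $E$ depending on finitely many sites satisfies
$$\frac{d}{dq}\mathbb P_q(E)\ge c_0\,\mathbb P_q(E)\big(1-\mathbb P_q(E)\big)\log\frac1{\max_Z\mathbb P_q(Z\text{ is pivotal for }E)}.$$
Let $t\ge2r$ and $B(y,3t)\subset B(x,R)$. Suppose that $Z$ is white and pivotal for $O(y,t)$. Then a white curve meeting $Z$ crosses one of the four rectangles in the short direction. So $\mathrm{Arm}(z,r,t/2)$ occurs, where $z$ is any fixed point of $Z\cap B(y,2t)$. By part 1, all pivotal probabilities are at most $C(r/t)^c/(1-p)$, uniformly in $q\in[1/2,p]$.

Integrating Talagrand's inequality from $1/2$ to $p$ and using (4), we find $L=L(A,p)\ge2$ such that
$$\mathbb P_p(O(y,t))\ge1-8^{-81}\qquad\text{for }t=Lr.$$

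We may assume $R\ge20t$. Suppose a white curve realizes $\mathrm{Arm}(x,r,R)$, and stop it on first reaching $\partial B(x,R/2)$. For every $y\in x+t\mathbb Z^2$ within sup-distance $t$ of the stopped curve, $O(y,t)$ fails and $B(y,3t)\subset B(x,R)$. These points contain a self-avoiding lattice path from $x$ with $n=\lceil R/(4t)\rceil$ vertices.

Any such path has at least $n/81$ vertices at mutual sup-distance at least $5t$, and their events $O(y,t)$ are independent. The arm probability is therefore at most $4^n8^{-n}$. ∎

**Proposition 9.** Suppose that $m$ is $(A,r_k)$-regular in $B(0,2^k)$ for all large $k$, where $A$ is fixed and
$$\sum_k(r_k/2^k)^4<\infty.$$
Then the conclusions of Theorem 1(a) hold for $m$.

*Proof.* We have $W(tR)=O(t^2)$ for each rectangle $R$. Lemma 7, applied to both colours, gives the crossing bounds.

For $p\ge1/2$ and any $x$, Lemma 8 gives $\mathbb P_p(\mathrm{Arm}(x,r_k,2^{k-1}))\to0$. So there is no infinite white cluster. Equivalently, there is no infinite black cluster for $p\le1/2$.

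Let $p>1/2$. Cover $B(0,2^{k-1})$ by $O((2^k/r_k)^2)$ squares of radius $r_k$. By Lemma 8, the probability that it contains a white curve of sup-diameter at least $2^{k-3}$ is at most
$$C(2^k/r_k)^2e^{-c2^k/r_k}\le C'(r_k/2^k)^4.$$
By Borel–Cantelli, a.s. for all large $k$, every rectangle in $B(0,2^{k-1})$ with both sides at least $2^{k-3}$ has black crossings in both directions.

For large $j$, take horizontal crossings of $[0,2^{j+1}]\times[0,2^j]$ when $j$ is even, and vertical crossings of $[0,2^j]\times[0,2^{j+1}]$ when $j$ is odd. Consecutive crossings meet, so there is an infinite black cluster. Also, $O(0,2^j)$ occurs for all large $j$. Any two infinite black clusters meet the resulting black circuit when $j$ is large, so they coincide. ∎

**Corollary 10 (Rolla's conjecture).** Add one diagonal, chosen arbitrarily, to each face of $\mathbb Z^2$. The resulting graph has site percolation threshold $1/2$.

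*Proof.* Choose $\varphi:\mathbb Z^2\to\mathbb R$ such that
$$\varphi(v)+\varphi(v+e_1+e_2)-\varphi(v+e_1)-\varphi(v+e_2)$$
is negative when the diagonal from $v$ to $v+e_1+e_2$ is chosen, and positive otherwise. By taking these differences absolutely summable with small sum, we can make $\|\varphi\|_\infty$ as small as we wish.

Assign each $y\in\mathbb R^2$ to the points $v$ minimizing $|y-v|^2+\varphi(v)$. The resulting convex cells are small perturbations of unit squares. The displayed difference vanishes for the function $v\mapsto|y-v|^2$, so its sign for $\varphi$ decides which diagonal pair of cells touches. The tessellation is therefore trivalent and has the required adjacency graph. Proposition 9 applies with constant $r_k$. ∎

## 5. Proof of Theorem 1

### 5.1 The trivalent planar case

We verify the hypothesis of Proposition 9. By (1), the stationary random measure
$$\nu=\sum_{Z\in M}\deg(Z)\operatorname{diam}(Z)^2\,\delta_{z(Z)}$$
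has finite intensity. By the spatial ergodic theorem [DV, §12.2], $\nu(B(0,r))/r^2$ converges a.s. to a finite translation-invariant limit $L$. Put $\kappa=4L+1$ and define the stationary field
$$\rho(y)=\sup\big(\{1\}\cup\{r\ge1:\nu(B(y,r))>\kappa r^2\}\big).$$
If $y\in B(0,2^{k+1})$ and $r\ge2^{k+1}$, then $B(y,r)\subset B(0,2r)$. Hence a.s., for all large $k$,
$$\rho\le2^{k+1}\quad\text{throughout }B(0,2^{k+1}). \tag{5}$$

Let $I_k=\int_{B(0,2^{k+1})}\rho(y)^2\,\mathbf 1_{\{\rho(y)\le2^{k+1}\}}\,dy$. By stationarity,
$$\mathbb E\sum_{k\ge0}16^{-k}I_k=16\,\mathbb E\Big[\rho(0)^2\sum_{k\ge0:\,2^{k+1}\ge\rho(0)}4^{-k}\Big]\le\frac{256}3. \tag{6}$$

Let $s_k$ be the supremum of 1 and of all $r\ge1$ such that $\nu(B(x,r))>4\kappa r^2$ for some $x\in B(0,2^k)$. For such $x$ and $r$, we have $\rho\ge2r$ throughout $B(x,r)$. For large $k$, (5) then gives $r\le2^k$, so $B(x,r)\subset B(0,2^{k+1})$ and $I_k\ge16r^4$. Thus $s_k^4\le1+I_k$ for large $k$. By (6), the terms $(s_k/2^k)^4$ are a.s. summable.

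A cell with barycentre $x\in B(0,2^j)$ has squared diameter at most $\nu(B(x,2s_j))\le16\kappa s_j^2=o(4^j)$. So for large $k$, every cell meeting $B(0,2^k)$ has its barycentre in $B(0,2^{k+1})$, and has diameter at most $r_k:=4\sqrt\kappa\,s_{k+1}$. If $t\ge r_k$ and $B(x,t)\subset B(0,2^k)$, then
$$W(B(x,t))\le\nu(B(x,2t))\le16\kappa t^2.$$
Proposition 9 now proves (a).

### 5.2 Higher valence in the plane

We *truncate* each node $x$ lying in at least four cells. On every edge at $x$, mark the point whose distance from $x$ is one third of the length of the shortest edge at $x$. Make the convex hull of these points a new cell $Z_x$, cutting the corresponding corners off the old cells. The result is a stationary trivalent tessellation $\widehat M$ with convex cells. Its graph is $G_M$ together with the new vertices $Z_x$, each joined to the cells that contained $x$.

The degrees of old cells at most double, and
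$$\deg(Z_x)\operatorname{diam}(Z_x)^2\le\sum_{Z\ni x}\operatorname{diam}(Z)^2.$$
Moving weights by a translation-covariant rule preserves their intensity. Hence $\widehat M$ satisfies (1), with constant at most $3\lambda$, and (a) applies to it.

Now $G_M$ is a subgraph of $G_{\widehat M}$, and deleting the new cells from a path in $G_{\widehat M}$ leaves a path in $G_M^*$. This proves (b).

Next fix a realization $m$ of valence at most $\Delta$, and number the cells at each truncated node. For $i<j\le\Delta$, form a multigraph by joining the $i$-th and $j$-th cells at each such node, when they exist. It is planar. Its multiplicities are at most two, since two cells share at most two nodes. Every finite subgraph therefore has a vertex of degree at most 10. By induction and compactness, the multigraph has an orientation with out-degrees at most 10.

Say that a cell *owns* $x$ if it is the tail of an edge arising from $x$ in one of these multigraphs. Each cell owns at most $5\Delta^2$ nodes. At each truncated node, at most one cell is not an owner.

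Take independent bits $\xi_Z\sim\mathrm{Ber}(1/4)$ for all cells $Z$, and $\xi_{Z,x}\sim\mathrm{Ber}(1/(4\Delta))$ whenever $Z$ owns $x$. Define two colourings.

- In $\widehat m$, an old cell $Z$ is white if $\xi_Z=1$, and $Z_x$ is white if some $\xi_{Z,x}=1$. These colours are independent, and each is white with probability at most $1/4$. So there is a.s. an infinite black path.
- In $m$, a cell is white if all its bits equal 1. These colours are independent, and each is white with probability at least $q=\frac14(4\Delta)^{-5\Delta^2}$.

An old cell that is black in $\widehat m$ is black in $m$. If $Z_x$ is black, then at most one cell at $x$ is white in $m$, so the black cells at $x$ are connected around $x$. Hence $G_m$ has an infinite black cluster, and monotonicity gives $p_c(G_m)\le1-q$. This proves (c) for $d=2$.

### 5.3 Higher dimensions

Let $\Pi$ be the projection onto the last $d-2$ coordinates. There are countably many nonempty intersections $F$ of finitely many cells. Almost every $y\in\mathbb R^{d-2}$ avoids the boundaries of all the convex sets $\Pi F$. For such $y$, each $F\cap\Pi^{-1}(y)$ is empty or has dimension $\dim F-(d-2)$. By stationarity, this holds a.s. for $y=0$.

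The section of $M$ by the plane $\Pi^{-1}(0)$ is thus a stationary planar tessellation. Its graph is a subgraph of $G_M$, and its valence is at most that of $M$. By Campbell's formula, its constant in (1) is at most
$$\mathbb E\sum_{z(Z)\in[0,1)^d}\operatorname{vol}_{d-2}(\Pi Z)\deg(Z)\operatorname{diam}(Z)^2\le\lambda.$$
The planar case now gives (c).

### 5.4 Optimality of the exponent

A level-0 square is a unit cell. A level-$n$ square is a $2\times2$ array of level-$(n-1)$ squares surrounded by a frame of thickness 1. Its side length is $3\cdot2^n-2$.

Divide this frame into $2n+1$ concentric square rings of equal thickness, indexed by $i=-n,\dots,n$. Each ring consists of four trapezoids. In ring $i$, cut each trapezoid into $2^{|i|}$ cells by dividing its parallel sides equally. The cells of the two extreme rings have lengths between 1 and 3. All degrees and the valence are therefore bounded by an absolute constant. For $1<s<2$, the sum of $\operatorname{diam}(Z)^s$ over a level-$n$ frame is $O(2^{sn})$.

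Place the origin uniformly in a level-$n$ square. For $j\le n$, it lies in a level-$j$ square with probability $1-O(2^{-j})$, and is then uniform in that square. As $n\to\infty$, the laws therefore converge in total variation on bounded windows. The limit is a stationary tessellation in which the origin lies in a level-$j$ square for all large $j$.

Level-$j$ frames have intensity at most $4^{-j}$. So (1) holds with any exponent $s\in(1,2)$, and hence with any $s\in[0,2)$, since all diameters are at least 1. Truncation as in Section 5.2 makes the tessellation trivalent and preserves these moment bounds.

Every bounded set is surrounded by infinitely many middle rings, each a cycle of four cells. For $p<1$, infinitely many of them are a.s. entirely white. Hence $p_c=1$. This completes the proof of Theorem 1. ∎

### 5.5 Examples

Let $N_0$ be the number of cells meeting $[0,1]^d$, and $D_0$ their largest diameter. Assigning each adjacent pair of cells to the barycentre of its intersection gives $\lambda\le\mathbb E[N_0^2D_0^d]$.

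For nondegenerate Poisson hyperplane and STIT tessellations, $N_0$ and $D_0$ have all moments. Indeed, $N_0$ is dominated by a polynomial in a Poisson variable in the first case, and by a Yule process in the second. The two models have the same typical cell, whose diameter has all moments (see [NW, SW]). Their valences are 4 and 3, respectively.

For a Voronoi tessellation, $D_0>r\ge1$ forces an empty ball of radius $r/4$ within distance $O(r)$ of the origin. So (1) holds whenever void probabilities decay faster than every power and counts in bounded sets have all moments. A planar Voronoi tessellation is trivalent if no four points are cocircular. Thus $p_c=1/2$ for the Voronoi tessellations of nonempty stationary planar determinantal processes, including the Ginibre process, and of the Matérn and Thomas cluster processes.

## 6. Proof of Theorem 3

We use the standard energy criteria for transience and recurrence [LP, Chapter 2]. We also use that $T$ is exhausted by finite triangulated discs.

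**(a)** Transience gives a unit flow of finite energy on the dual graph from a face $f_0$ to infinity. Read on the edges of $T$, it is an antisymmetric function $\alpha$ with $\sum_e\alpha(e)^2<\infty$. Its sum is 1 around $f_0$ and 0 around every other face.

Suppose the conclusion fails. By the zero–one law and colour symmetry, all clusters of both colours are a.s. finite. Every finite set is then surrounded by a black cycle. So infinitely many black clusters contain a cycle surrounding $f_0$.

Let $D\supset f_0$ be a finite triangulated disc. Complete it to a triangulation of the sphere by joining a new vertex to its boundary. Choose $g_f$ as in (3) for the faces $f\ne f_0$ of $D$, and put $g_f=0$ on all other faces.

Consider a black cluster in the interior of $D$ containing a cycle around $f_0$. Apply Lemma 6 to the block of that cycle and to its face containing the new vertex. This gives a class with $\operatorname{Re}\sum g_fX_f=\pm1$. By (2) and (3), the expected number of such clusters is at most $\frac12\sum_e\alpha(e)^2$. Letting $D$ exhaust $T$ gives a contradiction.

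**(b)** On a locally finite planar graph at $p=1/2$, the number of infinite black clusters is a.s. zero or a.s. infinite [GHZ, Theorem 1]; see also [Z, Theorem 2.3]. So it suffices to show that two fixed vertices $v,v'$ a.s. do not lie in distinct infinite black clusters.

Take a triangulated disc $D'$ containing both, and let $\varepsilon>0$. By recurrence there is a function $u$ of energy less than $\varepsilon$ that vanishes on $D'$ and equals 1 outside a finite set. Take a triangulated disc $D$ whose interior contains $D'$ and that set.

Reveal the black cluster of $v$ in $D$, together with its white neighbours. If it reaches $\partial D$, choose in it a simple path from $\partial D'$ to $\partial D$ that meets these cycles only at its ends. Cut the annulus between the cycles along this path. Attach $s$ to the inner boundary, $t$ to the outer boundary, and $s',t'$ to the two copies of the path. This is a quad, and the function $u$ shows that $\mathcal C\le2\varepsilon$.

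If $v'$ lies in a different infinite black cluster, this quad has a black crossing made of unrevealed vertices. Those vertices are conditionally independent and fair. Give the other inner vertices fresh independent colours. Theorem 2 then bounds the conditional probability of such a crossing by $3\mathcal C\le6\varepsilon$. Let $\varepsilon\to0$.

Finally, if $T$ has bounded degree, it is roughly isometric to its dual. The two graphs are then both transient or both recurrent [LP, Chapter 2]. ∎

## References

- [ADA] M. Aizenman, B. Duplantier, A. Aharony, Path-crossing exponents and the external perimeter in 2D percolation, *Phys. Rev. Lett.* 83 (1999).
- [B] I. Benjamini, Percolation and coarse conformal uniformization, arXiv:1510.05196.
- [Be] V. Beffara, Is critical 2D percolation universal?, in *In and Out of Equilibrium 2*, Birkhäuser, 2008.
- [BR1] B. Bollobás, O. Riordan, The critical probability for random Voronoi percolation in the plane is 1/2, *Probab. Theory Related Fields* 136 (2006).
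- [BR2] B. Bollobás, O. Riordan, Percolation on random Johnson–Mehl tessellations and related models, arXiv:math/0610716.
- [DV] D. Daley, D. Vere-Jones, *An Introduction to the Theory of Point Processes*, Vol. II, 2nd ed., Springer, 2008.
- [GHZ] A. Glazman, M. Harel, N. Zelesko, Planar percolation and the loop O(n) model, arXiv:2508.20917.
- [HS] C. Hongler, S. Smirnov, Critical percolation: the expected number of clusters in a rectangle, arXiv:0909.4490.
- [K] H. Kesten, *Percolation Theory for Mathematicians*, Birkhäuser, 1982.
- [KT] L. Köhler-Schindler, V. Tassion, Crossing probabilities for planar percolation, *Duke Math. J.* 172 (2023).
- [LP] R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.
- [NW] W. Nagel, V. Weiss, Crack STIT tessellations: characterization of stationary random tessellations stable with respect to iteration, *Adv. Appl. Probab.* 37 (2005).
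- [P] R. Peled, On the site percolation threshold of circle packings and planar graphs, arXiv:2001.10855.
- [R] L. T. Rolla, Site percolation on a disordered triangulation of the square lattice, arXiv:1704.04930.
- [S] S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, *C. R. Acad. Sci. Paris* 333 (2001).
- [SW] R. Schneider, W. Weil, *Stochastic and Integral Geometry*, Springer, 2008.
- [T] M. Talagrand, On Russo's approximate zero-one law, *Ann. Probab.* 22 (1994).
- [Z] S. Ziesche, Bernoulli percolation on random tessellations, arXiv:1609.04707.
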